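\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\dg}{\check{\mathfrak{g}}}
\newcommand{\dl}{\check{\mathfrak{l}}}
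\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nf}{\mathsf{f}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}

\title{Universal Pl\"ucker coordinates for the Wronski map\\ in every Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Karp and Purbhoo gave explicit commuting operators whose eigenvalues are the Pl\"ucker coordinates of the spaces of polynomials with a prescribed Wronskian. We extend their theorem from the Grassmannian to $\bG/\bP$, where $\bG$ is any complex simple group and $\bP$ is any maximal parabolic subgroup. The extension covers every Schubert cell on which the Wronski map is dominant, including all cells of the Cayley plane and of the Freudenthal variety. One formula works in all types. It gives the value of each operator on a cyclic vector, which is one of Kostant's harmonic forms. We also prove that the most direct generalization is false: for the Cayley plane and the Freudenthal variety, no commuting self-adjoint matrix polynomials on a fixed Hilbert space have their joint spectrum in the fibres of the Wronski map. The proofs use opers, the Knizhnik--Zamolodchikov equation, and configurations of isoclinic subspaces.
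\end{abstract}

\section{Introduction}

Only finitely many $d$-dimensional spaces of polynomials share a given Wronskian, and finding them is a classical problem of Schubert calculus. Mukhin, Tarasov, and Varchenko \cite{MTV09,MTV13} recognized it as an eigenvalue problem for the Gaudin model, and deduced the Shapiro--Shapiro conjecture. Karp and Purbhoo \cite{KP} made the answer explicit, by writing down commuting elements of $\CC[\mathfrak S_n]$ whose eigenvalues are the Pl\"ucker coordinates of the solutions.

The same problem can be posed for any simple group. The characters of $\mathfrak S_n$ and the KP hierarchy, on which \cite{KP} rests, are then no longer available. In this paper we extend the main theorem of \cite{KP} to all Lie types, and we show that one feature of its formulation cannot survive in types $E_6$ and $E_7$.

\subsection{The Wronski map on $\bG/\bP$}

Let $\bG$ be a simply connected complex simple group. Let $\fg$ be its Lie algebra, with Chevalley generators $e_i,f_i,h_i$, and put $e=\sum_i e_i$. Fix a node $p$ of the Dynkin diagram. It determines a fundamental weight $\omega$, a maximal parabolic subgroup $\bP$, and an irreducible representation $V$ with highest weight vector $v_\varnothing$. For $x\in V$, define the \defn{Wronskian}
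\[
\Wr(x):=\text{the coefficient of $v_\varnothing$ in $\exp(ue)x$}\ \in\CC[u].
\]
If $V$ is the $d$th exterior power of the space of polynomials of degree less than $m$, and $e$ is differentiation, this is the usual Wronskian. On the maximal orthogonal Grassmannian it is the square root of the Wronskian studied in \cite{Pu10}.

The Schubert cells of $\bG/\bP\subset\mathbb P(V)$ are indexed by minimal coset representatives $\nu$ in the Weyl group. The dimension of a cell is the length $|\nu|$. The degree of $\Wr$ on it is the height of $\omega-\nu\omega$, which is at least $|\nu|$ (Lemma~\ref{lem:finite}). So a general polynomial of this degree can be a Wronskian only if the two numbers agree. They agree when each letter of a reduced word $\nu=s_{i_n}\cdots s_{i_1}$, applied in turn to $\omega$, subtracts its simple root exactly once. Such elements are called $\omega$-minuscule, following Peterson (see \cite{St}), and we call them \defn{shapes}. If $\bG/\bP$ is minuscule then every $\nu$ is a shape. For a Grassmannian the shapes are the partitions in a rectangle.

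We order shapes by the left weak order, with least element $\varnothing$. Let $\nf^{\nu/\lambda}$ be the number of saturated chains from $\lambda$ to $\nu$, and put
\[
\nf^\nu:=\nf^{\nu/\varnothing},\qquad c_\nu:=\frac{|\nu|!}{\nf^\nu},\qquad v_\nu:=f_{i_n}\cdots f_{i_1}v_\varnothing,\qquad \cX^\nu:=\bN\cdot c_\nu v_\nu,
\]
where $\bN$ is the unipotent group generated by the $\exp(te_i)$. Thus $\cX^\nu$ is a normalized copy of the Schubert cell. Its points have the form $x=\sum_{\lambda\le\nu}\Delta^\lambda(x)v_\lambda$, and we call the $\Delta^\lambda$ the \defn{Pl\"ucker coordinates}. We have
\[
\Wr(x)=\sum_{\lambda\le\nu}\Delta^\lambda(x)\,u^{|\lambda|}/c_\lambda,
\]
which is monic of degree $n=|\nu|$. The \defn{inverse Wronski problem} asks for the fibre $\Wr^{-1}(g)\subset\cX^\nu$ over
\[
g(u)=(u+z_1)\cdots(u+z_n).
\]

For Grassmannians, let $\pi^\lambda_X$ be the central idempotent of $\CC[\mathfrak S_X]$ indexed by the partition $\lambda$, where $X\subseteq[n]=\{1,\dots,n\}$. The operators of Karp and Purbhoo are
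\begin{equation}\label{eq:KP}
c_\lambda\sum_{X\subseteq[n],\ |X|=|\lambda|}\pi^\lambda_X\prod_{i\notin X}(z_i+t).
\end{equation}
By \cite[Theorem 1.3]{KP} they commute, satisfy a translation identity and the Pl\"ucker relations, and generate the Bethe algebra of \cite{MTV13}. At $t=0$, their joint spectrum on the Specht module $M^\nu$ is $\Wr^{-1}(g)$, with multiplicities. Karp, Mukhin, and Tarasov \cite{KMT} identified \eqref{eq:KP} with the higher Gaudin Hamiltonians of \cite{ALTZ} and extended the result to quasi-exponentials. Zhu \cite{Zhu} enlarged the range in which the operators are positive semidefinite. These results all concern type $A$. The Gaudin models of types $B$ and $C$ were related to self-dual spaces of polynomials in \cite{LMV}.

\subsection{Universal Pl\"ucker coordinates}

Let $\dg$ be the Langlands dual of $\fg$, so that the roots of $\dg$ are the coroots $\alpha^\vee$ of $\fg$. Let $\dl\subset\dg$ be the Levi subalgebra obtained by omitting the node $p$. Let $\fu$ be the span of the root vectors $y_\alpha\in\dg$ of weight $-\alpha^\vee$ with $\langle\omega,\alpha^\vee\rangle=1$. This is an irreducible $\dl$-module. Its contravariant form induces a symmetric bilinear form $(\cdot,\cdot)$ on each tensor power, which is positive definite on real vectors. To a shape $\lambda$ we attach Kostant's vector \cite{Ko}
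\[
\xi_\lambda:=\bigwedge_{\alpha>0,\ \lambda\alpha<0}y_\alpha\ \in\ \Lambda^{|\lambda|}\fu\subseteq\fu^{\otimes|\lambda|},
\]
scaled so that $(\xi_\lambda,\xi_\lambda)=1$. It is the highest weight vector of an irreducible $\dl$-module $U_\lambda$.

Fix a shape $\nu$ of size $n$. For $X\subseteq[n]$, let $\dl$ act on the factors of $\fu^{\otimes n}$ indexed by $X$, and let $\Pi^\lambda_X$ be the projection onto the $U_\lambda$-isotypic component for this action. For $\lambda\le\nu$, define
\begin{equation}\label{eq:B}
B^\lambda(t):=c_\lambda\sum_{X\subseteq[n],\ |X|=|\lambda|}\Pi^\lambda_X\xi_\nu\prod_{i\notin X}(z_i+t).
\end{equation}

The Gaudin algebra $\cG(z)$ of $\dl$ is a commutative algebra of operators on $\fu^{\otimes n}$, which we recall in Section~\ref{sec:opers}. Put $M_\nu(z):=\cG(z)\xi_\nu$. The \defn{Bethe algebra} $\cB_\nu(z)$ is the algebra of operators that $\cG(z)$ induces on $M_\nu(z)$. An element of $\cB_\nu(z)$ is determined by its value on $\xi_\nu$. Here is our main result.

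\begin{theorem}\label{thm:main}
Let $\bG$ and $\bP$ be arbitrary, let $\nu$ be a shape of size $n$, and let $z\in\CC^n$. For all $\lambda\le\nu$ and $t\in\CC$ there is a unique operator $\beta^\lambda(t)\in\cB_\nu(z)$ with $\beta^\lambda(t)\xi_\nu=B^\lambda(t)$. Write $\beta^\lambda:=\beta^\lambda(0)$.
\begin{enumerate}[(i)]
\item The operators $\beta^\lambda(t)$ commute with each other.
\item They satisfy the translation identity
\[
\beta^\mu(s+t)=\sum_{\mu\le\lambda\le\nu}\frac{\nf^{\lambda/\mu}}{(|\lambda|-|\mu|)!}\,t^{|\lambda|-|\mu|}\beta^\lambda(s).
\]
\item For each $t$ they satisfy every polynomial relation that holds among the $\Delta^\lambda$ on $\cX^\nu$. In particular they satisfy the Pl\"ucker relations of $\bG/\bP$.
\item The operators $\beta^\lambda$ generate $\cB_\nu(z)$.
\item The eigenspaces of $\cB_\nu(z)$ are in bijection with the points $x\in\Wr^{-1}(g)$. On the eigenspace of $x$, the eigenvalue of $\beta^\lambda$ is $\Delta^\lambda(x)$.
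\item Let $\xi_x$ be the component of $\xi_\nu$ in the generalized eigenspace of $x$. The multiplicity of $x$ in $\Wr^{-1}(g)$ is $\mult(x)=\nf^\nu\,(\xi_x,\xi_x)$.
\item If $z\in\RR^n$, then each $\beta^\lambda$ is self-adjoint.
\end{enumerate}
\end{theorem}

In particular, a simple solution $x$ is read off from its eigenvector $\psi$ by the formula
\[
\Delta^\lambda(x)=(\psi,B^\lambda(0))/(\psi,\xi_\nu).
\]
Distinct generalized eigenspaces are orthogonal, and the proof also gives an identity in which the Gaudin algebra does not appear:
\begin{equation}\label{eq:gram}
\sum_{x\in\Wr^{-1}(g)}\mult(x)\,\Delta^\lambda(x)\Delta^\mu(x)=\nf^\nu\,\big(B^\lambda(0),B^\mu(0)\big).
\end{equation}

\begin{example}\label{ex:A}
For $\mathrm{Gr}(d,m)$ we have $\fu\simeq\CC^d\otimes\CC^{m-d}$. By Schur--Weyl duality, the highest weight vectors in $\fu^{\otimes n}$ of the same weight as $\xi_\nu$ form a copy of $\mathrm{End}(M^\nu)$. The vector $\xi_\nu$ becomes the identity matrix, and the form becomes $\tr(AB^{\mathsf T})/\nf^\nu$. The Gaudin algebra acts through left and right multiplication by the Bethe subalgebra of $\CC[\mathfrak S_n]$ \cite{MTV13,Pu23}. The projection $\Pi^\lambda_X$ multiplies by $\pi^\lambda_X$ on both sides. So $B^\lambda(t)$ is the matrix of \eqref{eq:KP}, and parts (i)--(vi) are the six parts of \cite[Theorem 1.3]{KP}.
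\end{example}

\begin{example}
Take type $D_4$, with $p=2$ the central node, and $\nu=s_1s_3s_4s_2$. Then $n=4$, $\nf^\nu=6$, and $\fu=(\CC^2)^{\otimes3}$. The relevant highest weight vectors form $S^{\otimes3}$, where $S\subset\CC^4$ is the hyperplane of vectors with sum zero, and $\xi_\nu$ spans $\Lambda^3S$. Let $Z$ be the compression of $\mathrm{diag}(z_1,\dots,z_4)$ to $S$. Its eigenvalues are the negatives of the roots of $g'$. For each of the three shapes $\lambda\le\nu$ of size $3$, the vector $B^\lambda(0)$ is obtained by applying $4Z$ to one factor of $\xi_\nu$. Since $\Delta^\nu=4$, the six solutions are the six ways to assign the eigenvalues of $Z$ to the three ratios $\Delta^\lambda/\Delta^\nu$.
\end{example}

\subsection{The exceptional minuscule varieties}

The space $M_\nu(z)$ moves with $z$, whereas the operators \eqref{eq:KP} also act on the fixed space $M^\nu$. One would like to keep this feature in every type. Define a \defn{constant model} for $\nu$ to be a nonzero finite-dimensional Hilbert space $\cH$ together with polynomials $\beta^\lambda\in\mathrm{End}(\cH)[z_1,\dots,z_n]$, for $\lambda\le\nu$, with the following property. For every $z\in\RR^n$ the operators $\beta^\lambda(z)$ are self-adjoint and commute, and each of their joint eigenvalues is a point of $\Wr^{-1}(g)$. We impose no symmetry and no bound on $\dim\cH$.

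\begin{theorem}\label{thm:no}
The open Schubert cells of the Cayley plane $E_6/\bP_1$ and of the Freudenthal variety $E_7/\bP_7$ have no constant model.
\end{theorem}

So no statement valid in all types can retain the fixed space.

\subsection{Outline}

Section~\ref{sec:background} collects background, including the theorems of Feigin--Frenkel and Rybnikov on which Theorem~\ref{thm:main} depends. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}. Section~\ref{sec:no} contains the proof of Theorem~\ref{thm:no}, which uses only Lemma~\ref{lem:finite} and linear algebra. In Section~\ref{sec:discussion} we give a scheme-theoretic refinement and some open problems.

\section{Background}\label{sec:background}

\subsection{Schubert cells and the Wronski map}

The \defn{depth} of a vector of weight $\eta$ in $V$ is the height of $\omega-\eta$. If $\lambda$ is a shape, then $v_\lambda$ is an extremal weight vector. Hence $e_iv_\lambda=v_{s_i\lambda}$ if $s_i\lambda<\lambda$, and $e_iv_\lambda=0$ otherwise. The span of the $v_\lambda$ with $\lambda\le\nu$ is therefore $\bN$-stable. The affine cone over the Schubert variety of $\nu$ is
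\[
\widehat\cX^\nu=\{0\}\cup\bigcup_{\lambda\le\nu}\CC^\times\cX^\lambda.
\]

\begin{lemma}\label{lem:finite}
The Wronskian of a point of $\bG/\bP$ is nonzero. On any Schubert cell, its degree is the depth of the corresponding extremal weight vector. If $\nu$ is a shape of size $n$, then $\Wr$ is a finite flat map of degree $\nf^\nu$ from $\cX^\nu$ to the space of monic polynomials of degree $n$. The only point over $(u+t)^n$ is $c_\nu\exp(te)v_\nu$.
\end{lemma}

\begin{proof}
Let $\bN^-$ be the unipotent group opposite to $\bN$. For all but finitely many $u$, the point $\exp(ue)x$ lies in a single opposite cell $\CC^\times\bN^-v$, where $v$ is extremal. Its component of least depth is then a nonzero multiple of $v$. The derivative $e\exp(ue)x$ can have no component of smaller depth. So $ev=0$, which means that $v$ is a highest weight vector and $\Wr(x)\ne0$.

In particular, for any extremal $v$ the polynomial $\Wr(v)$ is a nonzero monomial whose degree is the depth of $v$. It is the leading term of $\Wr$ on $\bN v$.

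It follows that $\Wr$ is a linear projection of the Schubert variety without base points. For a shape $\nu$ it is thus finite, of degree equal to the degree of that variety, which is $\nf^\nu$ by Chevalley's formula. The preimage of the monic polynomials of degree $n$ is $\cX^\nu$, and a finite map between smooth varieties of equal dimension is flat. The fibre over $u^n$ is finite and stable under the scalings $\Delta^\lambda\mapsto s^{n-|\lambda|}\Delta^\lambda$, so it consists of $c_\nu v_\nu$. Translating gives the last claim.
\end{proof}

\subsection{Kostant's vectors and the quadratic Hamiltonians}

The weights of $\dg$ lie in the Cartan subalgebra $\fh$ of $\fg$. Fix an invariant form on $\fg$. Its restriction to $\fh$ determines an invariant form on $\dg$, and we let $\Omega=\sum_a y_a\otimes y^a\in\dl\otimes\dl$ be the corresponding Casimir tensor of $\dl$. Let $\rho\in\fh$ be half the sum of the positive coroots. The highest weight of $\fu$ is $-h_p$, and $|\rho-h_p|=|\rho|$. The weight of $\xi_\lambda$ is $\eta_\lambda:=\lambda^{-1}\rho-\rho$. By \cite[Section 5]{Ko}, $\xi_\lambda$ spans the $\eta_\lambda$-weight space of $\Lambda^{|\lambda|}\fu$.

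Let $\Sing_\nu\subseteq\fu^{\otimes n}$ be the space of highest weight vectors of weight $\eta_\nu$. For distinct $z_i$, put
\[
\zeta_i:=\sum_{j\ne i}\frac{\Omega_{ij}}{z_i-z_j},\qquad K_\nu(z):=\Sing_\nu\cap\bigcap_i\ker\zeta_i.
\]

\begin{lemma}\label{lem:kostant}
\begin{enumerate}[(a)]
\item The antisymmetric tensors in $\fu^{\otimes k}$ that are killed by every $\Omega_{ij}$ form the module $\bigoplus_{|\lambda|=k}U_\lambda$. In particular $\xi_\nu\in K_\nu(z)$.
\item For generic $z$ we have $\dim K_\nu(z)\le\nf^\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y,y'\in\fu$, and let $a,b$ lie in the opposite root spaces, which we identify with $\fu^*$. The pairing of $\Omega(y\otimes y'-y'\otimes y)$ with $a\otimes b$ is
\[
([y,a],[y',b])-([y',a],[y,b])=-(a,[[y,y'],b]).
\]
The root vectors occurring in $\xi_\lambda$ commute. Otherwise the sum of two of their coroots would be an inversion of $\lambda$ whose pairing with $\omega$ is $2$. Hence every $\Omega_{ij}$ kills $U_\lambda$.

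Next consider the joint kernel of the Jucys--Murphy operators $J_k=\sum_{j<k}\Omega_{jk}$. The summands of $U_\lambda\otimes\fu$ have distinct highest weights, of the form $\eta_\lambda-\alpha^\vee$ with $\langle\omega,\alpha^\vee\rangle=1$. On such a summand, $\Omega$ acts by
\[
\tfrac12\big(|\lambda^{-1}\rho-\alpha^\vee|^2-|\rho|^2\big).
\]
This vanishes exactly when $\langle\alpha,\lambda^{-1}\rho\rangle=1$, that is, when $\lambda\alpha$ is a simple root $\alpha_i$. In that case $s_i\lambda$ is a shape covering $\lambda$, and the summand is isomorphic to $U_{s_i\lambda}$. By induction, the joint kernel of the $J_k$ is a sum of modules $U_\lambda$, with at most one summand for each saturated chain from $\varnothing$ to $\lambda$. Together with Kostant's multiplicity statement, this proves (a).

For (b), take $z_k=R^k$ with $R\to\infty$, as in \cite{MTV13}. Then $z_k\zeta_k\to J_k$, and the dimension of a kernel is upper semicontinuous.
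\end{proof}

\subsection{Opers and the Gaudin algebra}\label{sec:opers}

We refer to \cite{Fr05} for this material. Let $\bL\subset\bP$ be the Levi subgroup, with Lie algebra $\fl$, and put $e_\fl=e-e_p$. An \defn{oper} is a connection
\[
\nabla=\partial_u-e_\fl-b(u),\qquad b=\sum_{k\ge0}b_k,
\]
where $b_k$ takes values in the part of $\fl$ of principal degree $-k$. Opers are taken up to gauge transformations by $\bN^-\cap\bL$.

An oper has a regular singularity at $u=0$ if it can be written with $b_k=O(u^{-k-1})$ for all $k$. The singularity has \defn{weight} $\eta$ if the element $e_\fl-\rho+\sum_k\lim u^{k+1}b_k$ has the same $\bL$-invariants as $-\eta-\rho$. The same definitions apply at other points of $\CC$, by translation, and at $\infty$, with $u\to\infty$. For example, $b=-\eta/u$ has weight $\eta$ at both $0$ and $\infty$.

Let $\cW$ be the algebra of gauge-invariant differential polynomials in $b$. It is graded so that $b_k$ has degree $k+1$ and $\partial_u$ has degree $1$. Let $\VV=U(t^{-1}\dl[t^{-1}])$, graded by $\deg t^{-1}=1$. We regard $\VV$ as the vacuum module at the critical level, and we let $\fz\subset\VV$ be the space of $\dl[t]$-invariants. Define an antihomomorphism
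\[
\Phi_u:\VV\to\mathrm{End}(\fu^{\otimes n}),\qquad yt^{-k}\mapsto-\sum_i\frac{y^{(i)}}{(-z_i-u)^k}.
\]
The \defn{Gaudin algebra} $\cG(z)$ of \cite{FFR} is generated by the operators $\Phi_u(F)$ with $F\in\fz$, or equivalently by their Laurent coefficients at $u=\infty$. These coefficients are polynomials in $z$, so $\cG(z)$ is defined for all $z\in\CC^n$. It commutes with the diagonal action of $\dl$.

\begin{theorem}\label{thm:cited}
\begin{enumerate}[(a)]
\item {\upshape(Feigin--Frenkel \cite{FF}; see \cite{FFR,Fr05}.)} The space $\fz$ is a commutative subalgebra of $\VV$, stable under $d/dt$. There is a graded isomorphism $\fz\simeq\cW$ with the following property. On any tensor product of highest weight vectors, of weights $\eta_i$, the operator $\Phi_u(F)$ acts by the value of $F$ at $b=-\sum_i\eta_i/(u+z_i)$. These values determine $F$.
\item {\upshape(Rybnikov \cite{Ry20}.)} Let the $z_i$ be distinct. Then $\Sing_\nu$ is a cyclic $\cG(z)$-module. Suppose that an oper $\nabla$ has trivial monodromy, and that its only singularities are regular ones, of weight $-h_p$ at each $-z_i$ and of weight $\eta_\nu$ at $\infty$. Then some nonzero $\psi\in\Sing_\nu$ satisfies $\Phi_u(F)\psi=F(\nabla)\psi$ for all $F$.
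\end{enumerate}
\end{theorem}

The references treat semisimple Lie algebras. The centre of $\dl$ acts by scalars and only records the central component of $b$, so it causes no difficulty.

We need two further facts. First,
\begin{equation}\label{eq:sym}
\text{every element of $\cG(z)$ is symmetric for $(\cdot,\cdot)$.}
\end{equation}
Indeed, for each simple factor, $\fz$ is the centralizer of the Sugawara vector \cite{Ry08}. Hence transposition preserves $\fz$. It does not change the eigenvalues in Theorem~\ref{thm:cited}(a), so it fixes $\fz$ pointwise. The same argument for complex conjugation shows that $\Phi_u(F)$ is real when $F\in\cW$, $u$, and $z$ are real.

Second, consider
\[
T:=\tfrac12(e+b,e+b)+(\rho,b').
\]
This expression makes sense for any connection $\partial_u-e-b$ with $b$ in the negative Borel subalgebra of $\fg$. It is invariant under gauge transformations by $\bN^-$: an infinitesimal transformation $a$ changes the two terms by $(e,a')$ and $-(e,a')$. Since $\bN^-\cap\bL$ fixes $e_p$, we have $T\in\cW$. By Theorem~\ref{thm:cited}(a), $T$ corresponds to the Sugawara vector $\frac12\sum_a y_at^{-1}\,y^at^{-1}$ plus a central current. The double poles of $\Phi_u(T)$ have coefficient $\frac12(|\rho-h_p|^2-|\rho|^2)=0$, and so
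\begin{equation}\label{eq:T}
\Phi_u(T)=-\sum_i\frac{\zeta_i}{u+z_i}.
\end{equation}

\section{The Pl\"ucker relations and the spectrum}\label{sec:proof}

We first find elements of $\fz$ whose eigenvalues are ratios of Pl\"ucker coordinates. We then evaluate them on $\xi_\nu$, and finally show that $\xi_\nu$ gives equal weight to all points of a generic fibre.

\subsection{The oper of a point}

The following construction is a parabolic version of the correspondence between flags and Miura opers in \cite{Fr04,MV}.

\begin{proposition}\label{prop:oper}
For each shape $\lambda$ there is a real element $F^\lambda\in\cW$, homogeneous of degree $|\lambda|$, and for each shape $\nu$ and each $x\in\cX^\nu$ there is an oper $\nabla_x$, such that the following hold.
\begin{enumerate}[(a)]
\item $T(\nabla_x)=0$.
\item $\Wr(x)\,F^\lambda(\nabla_x)=\Delta^\lambda(\exp(ue)x)$.
\item For $F\in\cW$, the Laurent coefficients of $F(\nabla_x)$ at $\infty$ are regular functions of $x\in\cX^\nu$.
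\item If $\Wr(x)=g$ has distinct roots, then $\nabla_x$ satisfies the hypotheses of Theorem~\ref{thm:cited}(b).
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g=\Wr(x)$. Wherever $g(u)\ne0$ we can write
\begin{equation}\label{eq:n}
\exp(ue)x=g(u)\,\mathsf n(u)v_\varnothing,
\end{equation}
for a unique $\mathsf n(u)$ in the unipotent radical of the parabolic subgroup opposite to $\bP$. Choose $\gamma\in\bG$ with $\gamma v_\varnothing\in\CC x$. Then $\mathsf p(u):=\mathsf n(u)^{-1}\exp(ue)\gamma$ lies in $\bP$. The gauge transformation $\mathsf n^{-1}$ takes $\partial_u-e$ to $\partial_u-e-b$, where $e+b=\mathsf p'\mathsf p^{-1}$. Thus $b$ lies both in $\mathrm{Lie}(\bP)$ and in the negative Borel subalgebra, and hence in $\fl$. Put $\nabla_x:=\partial_u-e_\fl-b$. Part (a) follows from the gauge invariance of $T$.

For (b), let $b$ be arbitrary for the moment. By Drinfeld and Sokolov \cite{DS}, a unique gauge transformation $\mathsf m\in\bN^-$ takes $\partial_u-e-b$ to a connection $\partial_u-e-s$ with $e+s$ in the Kostant slice of $\fg$. The coordinates of $\mathsf m$ are real differential polynomials in $b$, compatible with the grading. The group $\bN^-\cap\bL$ fixes $e_p$ and $v_\varnothing$, so the coordinates of $\mathsf mv_\varnothing$ lie in $\cW$. Let $F^\lambda$ be the coefficient of $v_\lambda$. For $\nabla_x$ we have $s=0$ and $\mathsf m=\mathsf n$, and (b) follows from \eqref{eq:n}.

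Grade $\fg$ by the coefficient of $\alpha_p$, and let $A(u)$ be the component of $\log\mathsf n(u)$ of degree $-1$. Then $b=[e_p,A]$. The vector $Av_\varnothing$ determines $A$ linearly, and it is a component of $\exp(ue)x/g(u)$. Since $g$ is monic, (c) follows.

Now suppose that the roots of $g$ are distinct. The image of $\mathsf p(u)$ in $\bL$ is a rational flat section of $\nabla_x$, so the monodromy is trivial. The function $A$ has only simple poles, and its $f_p$-coefficient is $g'/g$. Thus $b$ has only simple poles and $b_0=h_p\,g'/g$. This gives a regular singularity of weight $-h_p$ at each $-z_i$.

At infinity, the depth $k$ part of $\exp(ue)x/g(u)$ is $O(u^{-k})$, and its coefficient of $u^{-k}$ does not depend on $x\in\cX^\nu$. So the singularity is regular, and we may compute its weight at $x=c_\nu v_\nu$. There $b_k(u)=u^{-k-1}b_k(1)$. Take $\gamma$ to be a representative of $\nu$. From $\exp(ue)=u^\rho\exp(e)u^{-\rho}$ we get $\mathsf p(u)=u^\rho\,\mathsf p(1)\,u^{-\nu^{-1}\rho}$. Project to $\bL$ and differentiate at $u=1$. This shows that $e_\fl+b(1)-\rho$ is $\bL$-conjugate to $-\nu^{-1}\rho=-\eta_\nu-\rho$.
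\end{proof}

\begin{corollary}\label{cor:basis}
For generic $z$, the space $K_\nu(z)$ has an orthogonal basis $(\psi_x:x\in\Wr^{-1}(g))$ with $\Phi_u(F)\psi_x=F(\nabla_x)\psi_x$ for all $F$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:cited}(b) provides an eigenvector $\psi_x$ for each of the $\nf^\nu$ points of the fibre. These lie in $K_\nu(z)$ by \eqref{eq:T} and Proposition~\ref{prop:oper}(a). Their joint eigenvalues are distinct by Proposition~\ref{prop:oper}(b). So they are independent, and orthogonal by \eqref{eq:sym}. They span by Lemma~\ref{lem:kostant}(b).
\end{proof}

\subsection{The explicit formula}

\begin{proposition}\label{prop:formula}
For all $z$ and all $\lambda\le\nu$, we have $g(u)\,\Phi_u(F^\lambda)\xi_\nu=B^\lambda(u)$.
\end{proposition}

\begin{proof}
Put $w_i=1/(u+z_i)$. By the definition of $\Phi_u$, the vector $\Phi_u(F^\lambda)\xi_\nu$ is a homogeneous polynomial of degree $|\lambda|$ in $w_1,\dots,w_n$, with constant coefficients. For generic $z$, the vector $\xi_\nu$ is a combination of the $\psi_x$. Proposition~\ref{prop:oper}(b) then shows that $\Phi_u(F^\lambda)\xi_\nu$ has at most a simple pole at each $u=-z_i$. Hence it has degree at most one in each $w_i$, and we can write
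\[
\Phi_u(F^\lambda)\xi_\nu=\sum_{|X|=|\lambda|}\chi_X\prod_{i\in X}w_i.
\]

To find $\chi_X$, set $w_j=0$ for $j\notin X$. Then $\Phi_u(F^\lambda)$ becomes the corresponding operator $\Phi^X_u(F^\lambda)$ on the factors indexed by $X$. Let $\mu$ be a shape with $|\mu|=|\lambda|$. On $\cX^\mu$, the coordinate $\Delta^\lambda$ is the constant $\delta_{\lambda\mu}c_\lambda$. So by Corollary~\ref{cor:basis} for $\mu$, the operator $\Phi^X_u(F^\lambda)$ multiplies $\xi_\mu$ by $\delta_{\lambda\mu}c_\lambda\prod_{i\in X}w_i$. It commutes with $\dl$, so it acts by this scalar on all of $U_\mu\subseteq\Lambda^{|X|}\fu$.

By Lemma~\ref{lem:kostant}(a), $\xi_\nu$ lies in the tensor product of $\bigoplus_\mu U_\mu$ with the remaining factors. Therefore $\chi_X=c_\lambda\Pi^\lambda_X\xi_\nu$.
\end{proof}

\subsection{Norms of the components}

Write $\partial_i=\partial/\partial z_i$. The next lemma takes the place of the asymptotic solutions of the Knizhnik--Zamolodchikov equation constructed in \cite{RV}. It requires no nondegeneracy of the Bethe equations.

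\begin{lemma}\label{lem:KZ}
Let $-z_1,\dots,-z_n,u,v$ be distinct, and let $A=\Phi_u(F)$ and $C=\Phi_v(F')$ with $F,F'\in\fz$. For each $i$ there is an operator $E$ such that $[C,\partial_iA]=[\zeta_i,E]$.
\end{lemma}

\begin{proof}
Let $\VV_\varepsilon$ be the vacuum module whose level is the critical form plus $\varepsilon(\cdot,\cdot)$. Its underlying space is $\VV$. Place it at the point $u$ of a line with coordinate $t$. Rational $\dl$-valued functions that are regular at $u$ and at the $-z_i$ then act on $\VV_\varepsilon\otimes\fu^{\otimes n}$, and the action is polynomial in $\varepsilon$.

Define $\widetilde\Phi_v$ on this space in the same way as $\Phi_v$, by letting $yt^{-k}$ act as $-y(t-v)^{-k}$. Since $\fz$ is commutative and stable under $d/dt$, all operators in $\widetilde\Phi_v(\fz)$, for all $v$, commute. Taking a residue of the image of the Sugawara vector, we see that $\widetilde C:=\widetilde\Phi_v(F')$ commutes with
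\[
\widetilde\zeta_i:=1\otimes\zeta_i+\sum_a\frac{y_a}{t+z_i}\otimes(y^a)^{(i)}.
\]

Let $\Psi(R\otimes w):=\Phi_u(R)w$. This is the map to the space of coinvariants \cite[Section 3]{FFR}. We have
\begin{equation}\label{eq:ward}
\Psi\widetilde C=C\Psi+\varepsilon\Theta,\qquad \Psi\widetilde\zeta_i=\zeta_i\Psi+\varepsilon\,\partial_i\Psi,
\end{equation}
where $\Theta$ is polynomial in $\varepsilon$. For the first identity, insert $F'$ at $v$ and take $\varepsilon=0$. The class of $F'\otimes R\otimes w$ can be computed by removing $F'$ first, which gives $\Psi\widetilde C$. It can also be computed by removing $R$ first, which gives $C\Psi$ because $F'$ is $\dl[t]$-invariant. The second identity is the Knizhnik--Zamolodchikov equation. Explicitly, it says that
\[
\sum_a\Phi_u\Big(\frac{y_a}{t+z_i}\cdot R\Big)(y^a)^{(i)}=[\zeta_i,\Phi_u(R)]+\varepsilon\,\partial_i\Phi_u(R).
\]
Both sides obey the Leibniz rule in $R$ with respect to $\Phi_u$, and they agree on the generators $yt^{-k}$.

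Now expand $\Psi\widetilde C\widetilde\zeta_i=\Psi\widetilde\zeta_i\widetilde C$ using \eqref{eq:ward}. Since $[C,\zeta_i]=0$, division by $\varepsilon$ gives
\[
C\,\partial_i\Psi+\Theta\widetilde\zeta_i=\zeta_i\Theta+(\partial_i\Psi)\widetilde C.
\]
Set $\varepsilon=0$ and restrict to $F\otimes\fu^{\otimes n}$, where $\widetilde C=1\otimes C$ and $\widetilde\zeta_i=1\otimes\zeta_i$. The lemma follows, with $E$ the restriction of $\Theta$.
\end{proof}

\begin{proposition}\label{prop:norm}
For generic $z$ and all $x,y\in\Wr^{-1}(g)$, we have
\[
(\xi_y,\partial_i\xi_x)=0\qquad\text{and}\qquad(\xi_x,\xi_y)=\delta_{xy}/\nf^\nu.
\]
\end{proposition}

\begin{proof}
The component $\xi_x$ is a multiple of $\psi_x$, and is locally holomorphic in $z$. Let $x\ne y$. Choose $A$ and $C$ in Lemma~\ref{lem:KZ} so that their eigenvalues satisfy $A_x\ne A_y$ and $C_x\ne C_y$. The symmetric operator $\zeta_i$ kills $\xi_x$ and $\xi_y$, so
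\[
(C_y-C_x)\,(\xi_y,(\partial_iA)\xi_x)=(\xi_y,[\zeta_i,E]\xi_x)=0.
\]
Differentiating $A\xi_x=A_x\xi_x$ and pairing with $\xi_y$ gives
\[
(\xi_y,(\partial_iA)\xi_x)=(A_x-A_y)\,(\xi_y,\partial_i\xi_x).
\]
Hence $(\xi_y,\partial_i\xi_x)=0$ for $x\ne y$. The same holds for $x=y$, because $\sum_x\xi_x=\xi_\nu$ is constant.

Thus $(\xi_x,\xi_x)$ is locally constant. It does not depend on the order of the $z_i$, since permuting the tensor factors changes $\xi_\nu$ only by a sign. So it is a locally constant function on a Zariski open subset of $\cX^\nu$, and hence constant. Its $\nf^\nu$ values on a fibre add up to $(\xi_\nu,\xi_\nu)=1$.
\end{proof}

\subsection{Final steps in the proof of Theorem~\ref{thm:main}}

Let $\widehat\beta^\lambda(t)$ be the polynomial part, in $t$, of $g(t)\Phi_t(F^\lambda)$. Its coefficients lie in $\cG(z)$ and are polynomials in $z$. By Proposition~\ref{prop:formula} it sends $\xi_\nu$ to $B^\lambda(t)$. Its restriction to $M_\nu(z)$ is the required operator $\beta^\lambda(t)$, and (i) follows. For real $z$ the operator $\widehat\beta^\lambda(0)$ is real and symmetric, which gives (vii).

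For generic $z$, the eigenvalue of $\widehat\beta^\lambda(t)$ on $\psi_x$ is $\Delta^\lambda(\exp(te)x)$. Suppose that an element of $\cG(z)$ depends polynomially on $z$ and kills every $\psi_x$ for generic $z$. Then it kills $\xi_\nu$ for all $z$, so it vanishes in $\cB_\nu(z)$ for all $z$. This principle proves (ii) and (iii), and shows that $\sum_\lambda\beta^\lambda u^{|\lambda|}/c_\lambda=g(u)$. Combined with Proposition~\ref{prop:oper}(c), it expresses each generator of $\cB_\nu(z)$ as a polynomial in the $\beta^\lambda$, which is (iv). We have thus obtained a surjection
\begin{equation}\label{eq:surj}
\CC[\Wr^{-1}(g)]\longrightarrow\cB_\nu(z),\qquad\Delta^\lambda\longmapsto\beta^\lambda.
\end{equation}

For any polynomial $a$ in the Pl\"ucker coordinates, we claim that
\[
\nf^\nu\,(\xi_\nu,a(\beta)\xi_\nu)=\sum_{x\in\Wr^{-1}(g)}\mult(x)\,a(x).
\]
For generic $z$ this follows from Proposition~\ref{prop:norm}. The right side is the trace of $a$ under a finite flat map, so both sides are polynomials in $z$, and the claim holds for all $z$. Taking $a=\Delta^\lambda\Delta^\mu$ gives \eqref{eq:gram}.

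Finally, let $a$ represent the idempotent of $\CC[\Wr^{-1}(g)]$ at a point $x$. Then $a(\beta)\xi_\nu=\xi_x$, and the claim reads $\nf^\nu(\xi_x,\xi_x)=\mult(x)$. This is (vi). In particular $a(\beta)\ne0$, so every point of the fibre occurs in the spectrum. Together with \eqref{eq:surj}, this proves (v). \qed

\section{The Cayley plane and the Freudenthal variety}\label{sec:no}

We now prove Theorem~\ref{thm:no}. A constant model turns out to be a system of projections with prescribed angles. We compute one invariant of this system exactly, on a small Schubert cell, and show that its value violates an inequality on the open cell. For an operator $R$, we write $\re R=(R+R^*)/2$ and $\im R=(R-R^*)/2$.

\subsection{Constant models as systems of projections}

\begin{lemma}\label{lem:model}
In a constant model for a shape $\nu$ of size $n$, we have
\[
\beta^\lambda=c_\lambda\sum_{|X|=|\lambda|}E^\lambda_X\prod_{i\notin X}z_i,
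\]
where the operators $E^\lambda_X$ have the following properties.
\begin{enumerate}[(a)]
\item For each $Y$, the $E^\lambda_Y$ with $|\lambda|=|Y|$ are orthogonal projections with sum $1$.
\item If $X\subseteq Y$, then $E^\mu_X$ commutes with $E^\lambda_Y$. On the image of $E^\lambda_Y$, these operators vanish unless $\mu\le\lambda$. If the image is nonzero, they define a constant model for $\lambda$ on it.
\item For each $\lambda\le\nu$, the sum $\sum_XE^\lambda_X$ is a positive scalar.
\item Suppose that $\nu$ covers exactly two shapes $\lambda=s_a\nu$ and $\lambda'=s_b\nu$, where $s_a$ and $s_b$ commute. Let $\mu=s_as_b\nu$. Then for $i\ne j$,
\[
\big(E^\lambda_{[n]\setminus i}-E^\lambda_{[n]\setminus j}\big)^2=\frac{c_\mu c_\nu}{c_\lambda c_{\lambda'}}\,E^\mu_{[n]\setminus\{i,j\}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For real $z$, the norm of $\beta^\lambda(z)$ is at most the largest value of $|\Delta^\lambda|$ on the fibre. By Lemma~\ref{lem:finite} and compactness, $\|x\|\le C\|\Wr(x)\|$ on $\widehat\cX^\nu$. Hence $\|\beta^\lambda(z)\|=O(\prod_i(1+|z_i|))$, and $\beta^\lambda$ has degree at most one in each variable. By scaling, we also have $\|\beta^\lambda(z)\|\le C'\|z\|^{n-|\lambda|}$ for all real $z$. So $\beta^\lambda$ is homogeneous of degree $n-|\lambda|$, and has the stated form.

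Divide all the $\beta^\mu$ by $\prod_{i\notin Y}z_i$ and let these variables tend to infinity. The limits are commuting self-adjoint operators. They satisfy the equations of $\widehat\cX^\nu$, and their Wronskian is $\prod_{i\in Y}(u+z_i)$. Each joint eigenvalue therefore lies in some $\cX^\lambda$ with $|\lambda|=|Y|$. On that cell $\Delta^\lambda=c_\lambda$, and the other coordinates of size $|Y|$ vanish. This gives (a) and (b).

Part (c) follows from the last claim of Lemma~\ref{lem:finite}, at $z=(1,\dots,1)$. For (d), the coordinates $\Delta^\nu,\Delta^\lambda,\Delta^{\lambda'},\Delta^\mu$ of a point of $\bN v_\nu$ have the form $1,t_a,t_b,t_at_b$, because $[e_a,e_b]=0$. Hence $\beta^\lambda\beta^{\lambda'}=\beta^\mu\beta^\nu$. Compare coefficients of $z_iz_j$, using $E^{\lambda'}_Y=1-E^\lambda_Y$.
\end{proof}

From now on, $m=5$ in type $E_6$ and $m=6$ in type $E_7$. We use Bourbaki's numbering, and define the shapes
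\[
(5)=s_6s_5s_4s_3s_1\ \text{ in }E_6,\qquad(6)=s_1s_3s_4s_5s_6s_7\ \text{ in }E_7.
\]
In both types, the only shape covering $(m)$ is $(m,1):=s_2(m)$, and the only shape covering $(m,1)$ is $(m,2):=s_4(m,1)$. The shapes below $(m,2)$ are the subdiagrams of a diagram with rows of lengths $m$ and $2$, in which the second row begins in column $m-2$. We name them by their row lengths. A single row has $\nf=1$, and
\[
\nf^{(m-2,1)}=1,\qquad\nf^{(m-1,1)}=\nf^{(m-1,2)}=2,\qquad\nf^{(m,1)}=3,\qquad\nf^{(m,2)}=5.
\]

Consider a constant model for $(m,2)$, with $n=m+2$. For distinct letters $i,j,k$, put
\[
P_i:=E^{(m-1,2)}_{[n]\setminus i},\qquad L_{ij}:=E^{(m)}_{[n]\setminus\{i,j\}},\qquad Q_{ijk}:=E^{(m-2,1)}_{[n]\setminus\{i,j,k\}}.
\]
Two of these projections commute when their index sets are nested, and $P_iL_{ij}=L_{ij}Q_{ijk}=0$. Applying Lemma~\ref{lem:model}(d) to $(m,2)$, $(m,1)$, and $(m-1,1)$ gives
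\begin{equation}\label{eq:angles}
\begin{aligned}
(P_i-P_j)^2&=(1-\sigma)(1-L_{ij}),&\sigma&=\tfrac{2m-1}{5(m+1)},\\
(L_{ij}-L_{ik})^2&=(1-\kappa)(1-P_i)(1-Q_{ijk}),\qquad&\kappa&=\tfrac{m-2}{3m},\\
(Q_{ijk}-Q_{ijl})^2&=(1-\tau)(1-L_{ij}),&\tau&=\tfrac{m-2}{2(m-1)}.
\end{aligned}
\end{equation}

Suppose that two projections on a space satisfy $(R-R')^2=1-c$ with $0<c<1$. Then $RR'R=cR$ and $R'RR'=cR'$, and their images are complementary subspaces of half the dimension. In particular
\[
P_iP_jP_i=\sigma P_i,\qquad L_{ij}L_{ik}L_{ij}=\kappa L_{ij},\qquad Q_{ijk}Q_{ijl}Q_{ijk}=\tau Q_{ijk}.
\]
Let $r$ be the rank of $P_iQ_{ijk}$. Then $P_i$ and $Q_{ijk}$ have rank $2r$, and $1-L_{ij}$ has rank $4r$. If $L_{ij}$ has rank $\ell$, then $(1-P_i)(1-Q_{ijk})$ has rank $r+\ell$, and also rank $2\ell$. So $\ell=r$ and $\dim\cH=5r$. In the next two subsections we use the norm $|R|^2=\tr(R^*R)/r$.

\subsection{Four letters}

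Fix four letters and call them $1,2,3,4$. Let $Q_k$ be the projection $Q$ indexed by the three letters other than $k$. For $i\ne k$, let $\cH_{ik}$ be the image of $P_iQ_k$. These twelve spaces span $\cH$, because the common kernel of the $P_i$ lies in the images of both $L_{12}$ and $L_{13}$. So the kernel of the summation map $\bigoplus\cH_{ik}\to\cH$ has dimension $7r$.

This kernel contains the arrays with all row sums zero, and the arrays with all column sums zero. Each of these subspaces has dimension $4r$, so their intersection $\mathcal R$ has dimension at least $r$. The three entries in a row or column of an element of $\mathcal R$ have equal norms. To see this for two of them, project onto the orthogonal complement of the space containing the third. Hence all twelve entries have the same norm. After rescaling, the coordinate maps are unitary isomorphisms $\iota_{ik}:\mathcal R\to\cH_{ik}$ with
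\[
\sum_k\iota_{ik}=0=\sum_i\iota_{ik}.
\]

If three isometries satisfy $\iota+\iota'+\iota''=0$, then $\iota^*\iota'=\iota'^*\iota''=\iota''^*\iota$, and this operator has real part $-\frac12$. So there are skew-adjoint operators $a_i,b_l$ on $\mathcal R$ such that
\[
\iota_{ik}^*\iota_{il}=-\tfrac12(1+\epsilon a_i),\qquad\iota_{il}^*\iota_{jl}=-\tfrac12(1+\epsilon b_l)
\]
for every permutation $(i,j,k,l)$ of $(1,2,3,4)$, where $\epsilon$ is its sign. They satisfy $a_i^2=1-4\tau$ and $b_l^2=1-4\sigma$. We may insert either $P_iQ_l$ or $Q_kP_j$ in the middle of $\iota_{ik}^*\iota_{jl}$ without changing it. This gives
\begin{equation}\label{eq:ab}
(1+\epsilon a_i)(1+\epsilon b_l)=(1-\epsilon b_k)(1-\epsilon a_j).
\end{equation}

\begin{lemma}\label{lem:four}
We have $a_1+a_2+a_3+a_4=0$. Consequently, the average of $\frac14|a_i+a_j|^2$ over $i\ne j$ is $(4\tau-1)/3$.
\end{lemma}

\begin{proof}
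Let $A=\sum a_i$, $B=\sum b_i$, and $s=a_i+a_j+b_k+b_l$. Write $\{\cdot,\cdot\}$ for the anticommutator. The self-adjoint and skew-adjoint parts of \eqref{eq:ab} are
\[
\{a_i,b_l\}=\{a_j,b_k\},\qquad2\epsilon s+[a_i,b_l]+[a_j,b_k]=0.
\]
Multiplying the second relation by $\epsilon$ and summing over all permutations gives $B=-A$.

Adding the second relation to its version with $k$ and $l$ exchanged gives $[a_i+a_j,b_k+b_l]=0$. So $s$ commutes with $a_i+a_j$. Likewise $-s=a_k+a_l+b_i+b_j$ commutes with $a_k+a_l$. Thus $A$ commutes with $s=(a_i-b_i)+(a_j-b_j)-A$ for all $i\ne j$, and hence with each $a_i-b_i$.

The first relation shows that $\{a_j,b_k\}=\{a_k,b_j\}$ for all $j,k$. Therefore
\[
\{A,a_i+b_i\}=\{A,b_i\}-\{B,a_i\}=0.
\]
It follows that $A$ anticommutes with $\{a_i+b_i,a_i-b_i\}=8(\sigma-\tau)$. This is a nonzero scalar, so $A=0$. Finally,
\[
\sum_{i<j}|a_i+a_j|^2=2\sum_i|a_i|^2+|A|^2=8(4\tau-1).\qedhere
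\]
\end{proof}

\subsection{An exact identity}

\begin{proposition}\label{prop:exact}
In a constant model for $(m,2)$, put $Y_{ijkl}:=\im(L_{ij}L_{ik}L_{il}L_{ij})$. These operators are nonzero, and
\[
\sum|Y_{ijkl}-Y_{jikl}|^2=\gamma\sum|Y_{ijkl}|^2,
\]
where the sums run over quadruples of distinct letters. Here $\gamma=8/15$ if $m=5$, and $\gamma=3/4$ if $m=6$.
\end{proposition}

\begin{proof}
Fix two letters, say $1$ and $2$, and let $k,l$ run over the other $m$ letters. Put $q_k=P_1Q_{12k}$ and $\bar q_k=P_1-q_k$. These projections have rank $r$. For $k\ne l$ they satisfy $q_kq_lq_k=\tau q_k$ and $\bar q_k\bar q_l\bar q_k=\tau\bar q_k$. Since $Q_{12k}$ commutes with $P_1,P_2,P_k$, we can write
\[
\frac{\im(P_1P_2P_kP_1)}{\sqrt\sigma\,(1-\sigma)}=S_k+\bar S_k,\qquad S_k=q_kS_kq_k,\quad\bar S_k=\bar q_k\bar S_k\bar q_k.
\]
The sum of all the $P_i$ is a scalar, so $\sum_kS_k=-\sum_k\bar S_k$. Expanding, and using $2\tau(m-1)=m-2$, we find
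\[
\sum_{k\ne l}|S_kq_l-q_kS_l|^2=m\sum_k|S_k|^2-2\Big|\sum_kS_k\Big|^2.
\]
The same holds with bars. Subtracting the two identities gives
\begin{equation}\label{eq:balance}
\sum_{k\ne l}\Big(|\bar S_k\bar q_l-\bar q_k\bar S_l|^2-|S_kq_l-q_kS_l|^2\Big)=m\sum_k\big(|\bar S_k|^2-|S_k|^2\big).
\end{equation}

\emph{The terms without bars.} Take $k=3$ and $l=4$. Then $q_3$ and $q_4$ project onto $\cH_{14}$ and $\cH_{13}$. We have $\iota_{14}^*P_2P_3\iota_{14}=-(1+b_4)^3/8$, whose imaginary part is $-(1-\sigma)b_4/2$. Hence
\[
\iota_{14}^*S_3\iota_{14}=-\frac{b_4}{2\sqrt\sigma},\qquad\text{and similarly}\qquad\iota_{13}^*S_4\iota_{13}=\frac{b_3}{2\sqrt\sigma}.
\]
The adjoint of \eqref{eq:ab} is $(1-b_4)(1-a_1)=(1+a_2)(1+b_3)$. It gives
\[
4\sqrt\sigma\;\iota_{14}^*(S_3q_4-q_3S_4)\iota_{13}=b_4(1-a_1)+(1-a_1)b_3=-(a_1+a_2)(1+b_3).
\]
Since $(1+b_3)/(2\sqrt\sigma)$ is unitary, we obtain
\begin{equation}\label{eq:unbarred}
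|S_k|^2=\frac{4\sigma-1}{4\sigma},\qquad|S_3q_4-q_3S_4|^2=\tfrac14|a_1+a_2|^2.
\end{equation}

\emph{The terms with bars.} Write $L=L_{12}$, and define maps from the image of $L$ to the image of $\bar q_k$ by
\[
\phi_k=-\frac{P_1P_2L_{1k}L}{\sqrt{\kappa(1-\kappa)\sigma(1-\sigma)}},\qquad\phi'_k=\frac{P_1L_{2k}L}{\sqrt{\kappa(1-\kappa)(1-\sigma)}}.
\]
The first relation in \eqref{eq:angles} gives
\begin{align*}
(1-P_1)P_2(1-P_1)&=(1-\sigma)(1-P_1-L),\\
(1-P_1)P_2P_1(1-P_2)&=-(1-\sigma)\big((1-P_1)(1-P_2)-L\big),
\end{align*}
and the same with $1$ and $2$ exchanged. It follows that, on the image of $L$,
\begin{equation}\label{eq:phi}
\begin{aligned}
LL_{1k}L_{1l}L&=\kappa^2+\kappa(1-\kappa)\,\phi_k^*\phi_l,\\
LL_{2k}L_{2l}L&=\kappa^2+\kappa(1-\kappa)\,\phi_k'^*\phi'_l,\\
LL_{1k}L_{2k}L&=\kappa^2+\kappa(1-\kappa)\sqrt\sigma\,\phi_k^*\phi'_k.
\end{aligned}
\end{equation}
The case $k=l$ shows that $\phi_k$ and $\phi'_k$ are unitary isomorphisms. For $k\ne l$, each left side is $\kappa^{3/2}$ times a unitary operator, while $\phi_k^*\phi_l$ and $\phi_k'^*\phi'_l$ are $\sqrt\tau$ times unitary operators. Multiplying each equation by its adjoint therefore determines the real parts:
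\[
\re\phi_k^*\phi_l=\re\phi_k'^*\phi'_l=\frac{\kappa-(1-\kappa)\tau}{2\kappa}=-\frac1{m-1},\qquad\re\phi_k^*\phi'_k=\theta:=\frac{\kappa-(1-\kappa)\sigma}{2\kappa\sqrt\sigma}.
\]

Next apply the second relation in \eqref{eq:angles} to $L_{1k}-L_{2k}$. Since $P_2L_{2k}=L_{1k}P_1=0$, it gives
\[
P_1P_2P_kP_1\bar q_k=\sigma\bar q_k+\frac{P_1P_2L_{1k}L_{2k}P_1}{1-\kappa}.
\]
Substitute $L_{1k}L_{2k}=\kappa^{-2}L_{1k}(LL_{1k}L_{2k}L)L_{2k}$ and use \eqref{eq:phi}. The right side becomes a real multiple of $\bar q_k$, minus $\kappa\sqrt\sigma(1-\sigma)\phi_k\phi_k'^*$. Hence $\bar S_k=\kappa(\phi'_k\phi_k^*-\theta\bar q_k)$, and so
\begin{equation}\label{eq:barred}
|\bar S_k|^2=\kappa^2(1-\theta^2),\qquad\bar S_k\bar q_l-\bar q_k\bar S_l=\kappa\,\phi'_k\big(\phi_k^*\phi_l-\phi_k'^*\phi'_l\big)\phi_l^*.
\end{equation}

\emph{Conclusion.} Let $\delta$ be the average of $|\phi_k^*\phi_l-\phi_k'^*\phi'_l|^2$ over all choices of the four letters $1,2,k,l$. Average \eqref{eq:balance} over the two fixed letters, and apply \eqref{eq:unbarred}, \eqref{eq:barred}, and Lemma~\ref{lem:four}. The result is
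\[
\delta=\frac m{m-1}(1-\theta^2)-\frac1{\kappa^2}\Big(\frac m{m-1}\cdot\frac{4\sigma-1}{4\sigma}-\frac{4\tau-1}3\Big).
\]
By \eqref{eq:phi}, we have $Y_{12kl}=\kappa(1-\kappa)\im\phi_k^*\phi_l$ and $Y_{21kl}=\kappa(1-\kappa)\im\phi_k'^*\phi'_l$. Also $|\im\phi_k^*\phi_l|^2=\tau-(m-1)^{-2}$. So $\gamma=\delta/(\tau-(m-1)^{-2})$, and the values are as follows.
\[
\begin{array}{c|ccccccc}
m&\sigma&\kappa&\tau&\theta^2&\delta&\tau-(m-1)^{-2}&\gamma\\\hline
5&3/10&1/5&3/8&1/30&1/6&5/16&8/15\\
6&11/35&2/9&2/5&7/880&27/100&9/25&3/4
\end{array}\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:no}}

Suppose that the open cell has a constant model. Now $n=16$ or $27$, and $d:=n-m$ is $11$ or $21$. We use the Hilbert--Schmidt norm and its real inner product. For $|X|=m$, put $\Lambda_X=E^{(m)}_X$. For distinct $k,l\in X$ and for $j\notin X$, put
\[
Y(X,k,l;j):=\im\big(\Lambda_X\Lambda_{X-k+j}\Lambda_{X-l+j}\Lambda_X\big),\qquad D(X,k,l):=\sum_{j\notin X}Y(X,k,l;j).
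\]
Let $\mathsf Y$ and $\mathsf D$ be the sums of the squared norms of all the $Y$'s and all the $D$'s, respectively.

If $X\subset Z$ and $|Z|=m+2$, then $\Lambda_X\le E^{(m,2)}_Z$, since no other shape of that size lies above $(m)$. So Proposition~\ref{prop:exact} applies on the image of each nonzero $E^{(m,2)}_Z$. For $Z=X+j+j'$, the operator $Y(X,k,l;j)$ is its $Y_{j'jkl}$. Some $\Lambda_X$ is nonzero by Lemma~\ref{lem:model}(c), so $\mathsf Y>0$. Summing the proposition over $Z$ gives
\[
\gamma(d-1)\mathsf Y=\sum_{X,k,l}\ \sum_{j\ne j'}|Y(X,k,l;j)-Y(X,k,l;j')|^2=2d\,\mathsf Y-2\mathsf D.
\]
Thus
\begin{equation}\label{eq:ratio}
\mathsf D/\mathsf Y=25/3\ \text{ in type }E_6,\qquad\mathsf D/\mathsf Y=27/2\ \text{ in type }E_7.
\end{equation}

We now bound this ratio. Fix a set $X_0$ of size $m-1$ and an element $l\in X_0$. Let $i,j$ run over the $d+1$ letters outside $X_0$. Abbreviate
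\[
\Lambda_i=\Lambda_{X_0+i},\qquad Y_{ij}=Y(X_0+i,i,l;j),\qquad D_i=\sum_{j\ne i}Y_{ij}.
\]
We have $Y_{ij}=\im(\Lambda_i\Lambda_j\Lambda_{X_0-l+i+j}\Lambda_i)$ and $\Lambda_j\Lambda_i\Lambda_j=\kappa\Lambda_j$. Hence $\Lambda_jY_{ij}\Lambda_j=-\kappa Y_{ji}$ and $|\Lambda_iD_j\Lambda_i|=\kappa|D_j|$. With $D_{ij}:=D_i-\kappa^{-1}\Lambda_iD_j\Lambda_i$, it follows that
\begin{align*}
\sum_{i\ne j}\langle Y_{ij},D_{ij}\rangle&=2\sum_i|D_i|^2,\\
\sum_{i\ne j}|D_{ij}|^2&=2(d+\kappa^{-1})\sum_i|D_i|^2-2\kappa^{-1}\Big|\sum_iD_i\Big|^2.
\end{align*}
The Cauchy--Schwarz inequality now gives
\[
\sum_i|D_i|^2\le\tfrac12(d+\kappa^{-1})\sum_{i\ne j}|Y_{ij}|^2.
\]
Summing over $X_0$ and $l$, we get $\mathsf D/\mathsf Y\le8$ in type $E_6$, and $\mathsf D/\mathsf Y\le51/4$ in type $E_7$. Both bounds contradict \eqref{eq:ratio}. \qed

\section{Discussion and open problems}\label{sec:discussion}

\subsection{A scheme-theoretic statement}

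For Grassmannians, the next result is due to Mukhin, Tarasov, and Varchenko \cite{MTV13}; see also \cite[Section 5.1]{KP}. Its hypothesis cannot be dropped, even in that case.

\begin{theorem}
If $z_1,\dots,z_n$ are distinct, then \eqref{eq:surj} is an isomorphism. Thus $\cB_\nu(z)$ is the coordinate ring of the fibre, and $\dim M_\nu(z)=\nf^\nu$.
\end{theorem}

\begin{proof}
Let $U\subset\CC^n$ be the locus of distinct coordinates, and let $\pi:\mathcal Y\to U$ be the pullback of the Wronski map. Then $\mathcal Y$ is smooth and $\pi$ is finite and flat. Let $\cG_U$ be the $\cO_U$-algebra generated by the Gaudin operators on $\Sing_\nu$. By Proposition~\ref{prop:oper} and Corollary~\ref{cor:basis}, it surjects onto $\cO_{\mathcal Y}$. Put
\[
\cL:=(\Sing_\nu\otimes\cO_U)\otimes_{\cG_U}\cO_{\mathcal Y}.
\]
The fibres of $\cL$ have dimension at most one, by the cyclicity in Theorem~\ref{thm:cited}(b). They are nonzero on a dense set. So $\cL$ is a line bundle.

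By duality for finite maps, $(\pi_*\cL)^\vee=\pi_*\cL'$ for a line bundle $\cL'$ on $\mathcal Y$. The bilinear form identifies $\pi_*\cL'$ with a subbundle of $\Sing_\nu\otimes\cO_U$ whose generic fibre is $K_\nu(z)$. Thus $\xi_\nu$ is a section of $\cL'$, and it suffices to show that this section has no zeros.

Suppose that it vanishes along a divisor. Near a general point of the divisor, choose analytic coordinates in which the divisor is $y=0$ and $\pi$ is $(y,\dots)\mapsto(t,\dots)$ with $t=y^k$. Then $y\xi_\nu$ and $y^{-1}\xi_\nu$ are local sections of $\cL'$. Extended by zero on the other sheets, they are holomorphic $\Sing_\nu$-valued functions of $z$. But Proposition~\ref{prop:norm} gives
\[
\big(\partial_t(y\xi_\nu),\,y^{-1}\xi_\nu\big)=\frac1{\nf^\nu}\sum_{y^k=t}\frac1y\frac{\partial y}{\partial t}=\frac1{\nf^\nu\,t},
\]
which has a pole. This is a contradiction.
\end{proof}

\subsection{Open problems}

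For nonnegative $z$, the operators \eqref{eq:KP} at $t=0$ are visibly positive semidefinite, and by Lemma~\ref{lem:model} the same is true in every constant model. Formula \eqref{eq:B} does not make positivity visible, and we have not addressed positivity here. Theorem~\ref{thm:no} shows that constant models cannot account for it in all types.

\begin{problem}
Can the signs of the pairings $(\xi_x,B^\lambda(0))$, for nonnegative $z$, be read directly from \eqref{eq:B}?
\end{problem}

The proof of Theorem~\ref{thm:no} uses all $16$ or $27$ letters, although Proposition~\ref{prop:exact} involves only $7$ or $8$.

\begin{problem}
Find the smallest Schubert cells of the Cayley plane and of the Freudenthal variety that have no constant model.
\end{problem}

Shapes and the Wronski map are also defined for Kac--Moody groups, but our proof relies on Theorem~\ref{thm:cited} and on the Kostant slice of $\fg$.

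\begin{problem}
Does \eqref{eq:gram} hold for all shapes in a symmetrizable Kac--Moody group?
\end{problem}

\end{document}
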